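# The Integrals of Motion and the Excited States of the Quantum Sine-Gordon Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the commuting transfer matrix of the massive sine-Gordon model on a circle, for $\beta^2<4\pi$ and arbitrary mass. We prove that it commutes with the Hamiltonian and that its asymptotics give the energy and the momentum, as Bazhanov, Lukyanov and Zamolodchikov conjectured. For the periodic field we construct a Baxter operator. We deduce that every eigenstate is described by a solution of the Bethe equations, and we obtain an exact formula for every energy level. For generic parameters, different states have different solutions.

## 1 Introduction

In this paper we use the nonlocal integrals of motion to study the whole spectrum of the quantum sine-Gordon Hamiltonian. We begin with the background.

The sine-Gordon equation has infinitely many conservation laws, which Feigin and Frenkel quantized [FF]. Bazhanov, Lukyanov and Zamolodchikov [BLZ1] built a transfer matrix from two screening currents. Its Taylor coefficients are the nonlocal integrals of motion. Feigin, Kojima, Shiraishi and Watanabe [FKSW] found an elliptic deformation of the local and the nonlocal integrals, invariant under the Dynkin automorphism. Feigin, Jimbo and Mukhin [FJM] related it to the Bethe Ansatz. All these operators act in one chiral half of a massless theory. The model from which the subject starts is massive:
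$$H=H_0-2\mu\int_0^{2\pi}:\!\cos\beta\phi(y)\!:dy,\qquad g=\frac{\beta^2}{8\pi}.$$

Its energy levels were predicted from lattice regularizations [DV, FMQR, FRT], and the relation between $\mu$ and the mass was predicted in [Z]. In [BLZ2] a transfer matrix was proposed for the massive theory. It was conjectured to commute with the Hamiltonian and to produce the local integrals in its asymptotics, and a Baxter operator was expected to determine the spectrum. Mathematical results include the construction of the model [Fr, BR], the free fermion point [BMW], lattice versions [NT], and real solutions of the massless Bethe equations [CM]. We know of no published derivation of the excited levels from the continuum Hamiltonian away from the free fermion point.

We prove the following for $0<g<1/2$ and all $\mu>0$.

* In every sector, the transfer matrix commutes with $H$, and its asymptotics give $H\pm P$, where $P$ is the momentum (Theorems 3.1, 3.2).
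* For the periodic field there is an orthonormal eigenbasis in which each vector has Bethe roots $x_j,\bar x_j$ and integers $l_j,\bar l_j$. With explicit $F$ and $\Lambda$, and a proviso for rational $g$, its energy is (Theorems 4.1, 4.2)
$$E=\sum_j(l_j+\bar l_j)-\frac1{12}-\frac1\pi\sum_{j,k}F\Big(\frac{\Lambda}{x_j\bar x_k}\Big).$$
* For generic $g$ and $\mu$, the Bethe roots determine the state (Theorem 4.3).

We use no lattice limit and no hypothesis on the position of the roots. We pass to the light-cone frame, where the interaction consists of screening charges (compare [MT]). There the monodromy matrices are unitary on certain rays of the spectral parameter, and this gives sharp operator bounds. The Hamiltonian is extracted from the transfer matrix by means of the Ising representation of Anderson and Yuval [AY] and Shlosman's inequalities [S]. Our Baxter operator follows the idea of Pasquier and Gaudin [PG] of quantizing a Bäcklund transformation (see also [BCZ, R]). It contains the Dynkin automorphism.

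We do not prove that every solution of the Bethe equations comes from an eigenvector, and we do not classify the solutions. The Bethe equations are obtained only for the periodic field. Of the expansion conjectured in [BLZ2] we prove the leading term and the first correction.

Section 2 defines the model. Section 3 treats the transfer matrix, and Section 4 the Bethe Ansatz. The Appendix collects estimates of Coulomb integrals.

## 2 The Sine-Gordon Model

We fix $0<g<1/2$ and set
$$q=e^{i\pi g},\quad \xi=\frac g{1-g},\quad \rho=\frac1{2-2g}=\frac{1+\xi}2,\quad c=\frac1{2\cos(\pi\xi/2)},\quad m=\tan\frac{\pi\xi}2 .$$
The circle has length $2\pi$; other lengths are obtained by rescaling $\mu$. The letters $\varepsilon,a,b$ denote signs. We write $\sigma={\rm diag}(1,-1)$, and $\sigma_\pm$ for the raising and lowering matrices. A bar refers to the second chirality, and a star to the adjoint. "PL" means the Phragmén–Lindelöf theorem.

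### 2.1 Free Field Realization

Let $F_n$ $(n\in\mathbb R)$ be copies of the Fock space of the oscillators $[a_k,a_l^*]=\delta_{kl}$ $(k,l\ge1)$, with vacua $|n\rangle$. We regard $n$ as an operator. A vector is *finite* if it is a finite combination of monomials in the $a_k^*$ applied to vacua. Set
$$N=\sum_k ka_k^*a_k,\qquad L_0=gn^2+N,\qquad \varphi(u)=\sum_k\sqrt{2g/k}\,(a_ke^{-iku}+a_k^*e^{iku}).$$
The screening currents are $V_\varepsilon(u)=e^{ig(2\varepsilon n-1)u}\,{\sf e}_\varepsilon:\!e^{i\varepsilon\varphi(u)}\!:$, where ${\sf e}_\varepsilon$ shifts $n$ by $\varepsilon$. Conjugation by $e^{ihL_0}$ shifts $u$ by $h$.

For $u_1>\dots>u_k>u_1-2\pi$, normal ordering gives the following map from $F_n$ to $F_{n'}$:
$$V_{\varepsilon_1}(u_1)\cdots V_{\varepsilon_k}(u_k)=q^{((n'-n)^2-k)/2}\,\Delta\;e^{ig(n+n')\sum\varepsilon_ju_j}:\!e^{i\sum\varepsilon_j\varphi(u_j)}\!:,\tag{2.1}$$
where $\Delta=\prod_{i<j}|2\sin\frac{u_i-u_j}2|^{2g\varepsilon_i\varepsilon_j}$. For $0<u-u'<2\pi$ we have
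$$V_\varepsilon(u)V_{\varepsilon'}(u')=q^{2\varepsilon\varepsilon'}V_{\varepsilon'}(u')V_\varepsilon(u),\qquad V_\varepsilon(u+2\pi)=q^{4\varepsilon n-2}V_\varepsilon(u).\tag{2.2}$$
The Dynkin automorphism $\eta$ is the unitary involution $|n\rangle\mapsto|-n\rangle$, $a_k\mapsto-a_k$. It exchanges $V_+$ and $V_-$.

### 2.2 Ordered Exponentials

For an interval $J$ of length $|J|\le2\pi$ and matrices $M_\pm$, set
$$X_J(\varepsilon_1,\dots,\varepsilon_k)=\int_{u_1>\dots>u_k,\ u_j\in J}V_{\varepsilon_1}(u_1)\cdots V_{\varepsilon_k}(u_k)\,du,$$
$$\Omega_J[M]=\sum_{k\ge0}\sum_{\varepsilon}X_J(\varepsilon_1,\dots,\varepsilon_k)\otimes M_{\varepsilon_1}\cdots M_{\varepsilon_k}.$$
We omit $J$ when $J=[0,2\pi]$. The screening charges are $S_\varepsilon=X(\varepsilon)$. By the Appendix, these integrals converge absolutely between finite vectors, and products may be computed under the integral sign.

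**Lemma 2.1.** *Let $M_\pm$ be real with $M_-=M_+^t$. Let $Y(\zeta)$ be the part of a matrix entry of $\Omega_J[q^{1/2}\zeta M]$ that changes $n$ by a fixed integer. Suppose that its matrix elements between finite vectors are $O(\exp((\tau+\delta)\zeta^{2\rho}))$ as $\zeta\to+\infty$, for all $\delta>0$. Then*
$$\|Y(\zeta)\|\le\max\big(1,|\exp(\tau(\zeta^2)^\rho)|\big).$$
*The hypothesis holds with $\tau=C|J|\,\|M_+\|^{2\rho}$.*

*Proof.* By (2.1) and Lemma A.1 the series converges on finite vectors, and the matrix elements are $O(\exp(C|J|\,\|\zeta M_+\|^{2\rho}))$.

If $q^{1/2}\zeta$ is imaginary, then $\Omega_J$ is an isometry. Indeed, the nonconstant terms of $\Omega_J^*\Omega_J$ cancel in pairs, according to the factor that contains the largest $u_j$. Thus $\|Y\|\le1$ for $\arg\zeta^2=\pi(1-g)$. By (2.1), $Y(\zeta^*)^*$ is, up to a phase, an operator of the same kind built from the matrices $M_{-\varepsilon}$. So $\|Y\|\le1$ for $\arg\zeta^2=-\pi(1-g)$ as well.

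These rays cut the $\zeta^2$-plane into two sectors. One has opening $2\pi g<\pi/\rho$, and PL bounds $\|Y\|$ there by $1$. The other is a half-plane in the variable $(\zeta^2)^\rho$, and PL bounds $\|Y\|$ there by $|\exp(\tau(\zeta^2)^\rho)|$. Q.E.D.

**Proposition 2.2.** *We have $\|X_J(\varepsilon_1,\dots,\varepsilon_k)\|\le(C|J|/k)^{(1-g)k}$.*

*Proof.* On the space with basis $e_0,\dots,e_k$, let $M_{\varepsilon_j}$ send $e_j$ to $e_{j-1}$ and let $M_{-\varepsilon_j}$ send $e_{j-1}$ to $e_j$, adding the contributions of all $j$. The coefficient of $\alpha^k$ in the entry $(0,k)$ of $\Omega_J[\alpha M]$ is $X_J(\varepsilon_1,\dots,\varepsilon_k)$. Apply Lemma 2.1 and Cauchy's estimate. Q.E.D.

Hence $\Omega_J[M]$ converges in norm for arbitrary bounded operators $M_\pm$. (For boundedness of smeared vertex operators compare [BMT].) If $M_\varepsilon$ is proportional to $\sigma_\varepsilon$, reordering by (2.2) gives the product rule
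$$\Omega[M]\,q^{-n\sigma}\,\Omega[M']=\Omega\big[M_\varepsilon\otimes1+q^{-\varepsilon\sigma}\otimes M'_\varepsilon\big]\,q^{-n\sigma}.\tag{2.3}$$

### 2.3 The Hamiltonian

The sector with quasi-momentum $\theta\in\mathbb R$ and soliton number $w\in\mathbb Z$ is
$$\mathcal H_{\theta,w}=\bigoplus_{j\in\mathbb Z}F_{j+\theta+w/4g}\otimes F_{j+\theta-w/4g}.$$
The periodic field corresponds to $\mathcal H_{0,0}$. Set
$$H_0=L_0+\bar L_0-\tfrac1{12},\qquad P=L_0-\bar L_0,\qquad \Phi(u,\bar u)=\sum_\varepsilon V_\varepsilon(u)\otimes V_\varepsilon(\bar u),\qquad \nu=\frac{i\mu}2.$$
Here $u=t+y$ and $\bar u=t-y$, and $\Phi$ is the field $2:\!\cos\beta\phi\!:$. For $r<1$, replace $a_k$ by $r^ka_k$ in $\varphi$. This gives a bounded field $\Phi_r$ and a self-adjoint operator $H_r=H_0-\mu\int_0^{2\pi}\Phi_r(y,-y)\,dy$.

**Proposition 2.3.** *As $r\to1$, $e^{-itH_r}$ converges strongly to a unitary group $e^{-itH}$, and $H$ has compact resolvent. After a unitary change of frame, the operator $I=(H+P)/2$ satisfies*
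$$e^{-ihI}=e^{-ih(L_0-1/24)}\,\Omega_{[0,h]}[\nu\bar S_\pm]\qquad(0\le h\le2\pi).\tag{2.4}$$
*In the same frame, $\bar I=(H-P)/2$ satisfies the formula with the chiralities exchanged.*

*Proof.* By (2.2), $\Phi$ is single valued on the cylinder and commutes with itself at spacelike separation. For a region $O$ between two Cauchy curves, let $U(O)$ be the time-ordered exponential of $\nu\int_O\Phi\,du\,d\bar u$. By the Appendix, its $k$-th term sends a finite vector to a vector of norm at most $C^kk^{-(1-2g)k}$. So the series converges. The usual identities hold order by order: $U(O)$ is unitary, and it factorizes when $O$ is cut along a Cauchy curve. For the strip $0<t<t_0$ the bound is uniform in $r$, and $e^{-it_0H_0}U$ is the strong limit of $e^{-it_0H_r}$.

Let $\Sigma$ be the closed curve $\{u=0,\ 0\le\bar u\le2\pi\}\cup\{\bar u=0,\ 0\le u\le2\pi\}$. Let $O_0$ be the region between $t=0$ and $\Sigma$. We cut the region between $t=0$ and $\Sigma+(h,0)$ along $t=h/2$, and alternatively along $\Sigma$. Comparing the two factorizations gives
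$$U(O_0)\,e^{-ihI}\,U(O_0)^{-1}=e^{-ih(L_0-1/24)}\,U([0,h]\times[0,2\pi]).$$
In this rectangle, two points ordered differently by $t$ and by $u$ are spacelike separated. So we may order by $u$. The integrals over $\bar u$ then give the charges $\bar S_\varepsilon$, and we get (2.4). The curve $\Sigma$ is symmetric in $u$ and $\bar u$, which gives the formula for $\bar I$.

By Proposition 2.2, in the new frame $\|e^{-ihH}-e^{-ihH_0}\|=O(h^{1-g})$. So $h^{-1}\int_0^he^{-itH}dt$ has essential norm $O(h^{1-g})$. A point of the essential spectrum of $H$ would make this norm at least $1-O(h)$. Q.E.D.

From now on we work in this frame.

**Proposition 2.4.** *An eigenvector $\Psi$ of $I$ lies in the domain of $L_0^{1/2}$. For finite $v$ it satisfies*
$$\big(I+\tfrac1{24}\big)\langle v,\Psi\rangle=\langle L_0v,\Psi\rangle+i\nu\sum_\varepsilon\langle v,V_\varepsilon(0)\bar S_\varepsilon\Psi\rangle,\tag{2.5}$$
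*where $I$ also denotes the eigenvalue.*

*Proof.* By (2.4), $\|(e^{ihL_0}-1)\Psi\|=O(h^{1-g})$, and $1-g>1/2$. This gives the first claim. Since $\|e^{-hN}V_\varepsilon(0)v\|^2=O(h^{-2g})$, the vector $(1+L_0)^{-1/2}V_\varepsilon(u)v$ has finite norm and is continuous in $u$. Now differentiate (2.4) at $h=0$. The terms of higher order in $\nu$ are $O(h^{2-2g})=o(h)$. Q.E.D.

## 3 The Transfer Matrix ${\bf T}(x)$

### 3.1 Transfer Matrix

We introduce spectral parameters
$$\alpha=q^{1/2}\zeta,\qquad\bar\alpha=q^{1/2}\bar\zeta,\qquad \zeta\bar\zeta=\frac\mu{4\sin\pi g},$$
so that $\alpha\bar\alpha(1-q^{-2})=\nu$. We set
$$x=-\kappa\Big(\frac{2\pi\zeta}{\Gamma(g)}\Big)^2,\qquad \bar x=-\kappa\Big(\frac{2\pi\bar\zeta}{\Gamma(g)}\Big)^2,\qquad \kappa=\Big(\frac{2\sqrt\pi\,\Gamma(\xi/2)}{\Gamma(\rho)}\Big)^{1/\rho}.$$
Then
$$x\bar x=\Lambda=(\pi M)^{2/\rho},\qquad M=\frac{2\Gamma(\xi/2)}{\sqrt\pi\,\Gamma(\rho)}\Big(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\Big)^\rho .$$
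The constant $M$ is the mass scale of [Z].

**Definition 3.1.** Let $G(\alpha)=\Omega[\alpha(q-q^{-1})\sigma_\pm]$. The transfer matrix on $\mathcal H_{\theta,w}$ is
$${\bf T}(x)=\sum_{a,b}q^{-2an}\,G_{ab}(\alpha)\otimes G_{ab}(-\bar\alpha).$$

This is the operator of [BLZ2] in our conventions. It is bounded and holomorphic in $x\in\mathbb C^\times$. Exchanging the chiralities multiplies it by $(-1)^w$. The main results of this section are the following.

**Theorem 3.1.** *The operator ${\bf T}(x)$ is self-adjoint for $x>0$, and*
$$[{\bf T}(x),{\bf T}(x')]=[{\bf T}(x),H]=[{\bf T}(x),P]=0.$$

So $\mathcal H_{\theta,w}$ has an orthonormal basis of joint eigenvectors.

**Theorem 3.2.** *Let $T(x),E,P$ be the eigenvalues on a joint eigenvector. Then*
$$\log T(x)=mx^\rho-2\pi(E+P)x^{-\rho}+o(x^{-\rho})\qquad(x\to+\infty),$$
$$\log\big((-1)^wT(x)\big)=m\bar x^\rho-2\pi(E-P)\bar x^{-\rho}+o(\bar x^{-\rho})\qquad(\bar x\to+\infty).$$

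### 3.2 Proof of $[{\bf T}(x),{\bf T}(x')]=0$

Put $\hat G(\alpha)=G(\alpha)q^{-n\sigma}$. In the second tensor factor use $\bar n+w/2g$ in place of $n$. Then
$${\bf T}(x)=q^{-2n^2}\,{\rm tr}\big(\hat G(\alpha)\otimes\hat G(-\bar\alpha)^t\big)\,q^{2n^2}.\tag{3.1}$$
Let $R(z)$ be the symmetric six-vertex matrix with weights $q-z^2/q$, $1-z^2$ and $(q-q^{-1})z$. A direct check gives
$$R(\alpha/\alpha')(\alpha\sigma_\varepsilon\otimes1+\alpha'q^{-\varepsilon\sigma}\otimes\sigma_\varepsilon)=(\alpha\sigma_\varepsilon\otimes q^{-\varepsilon\sigma}+\alpha'1\otimes\sigma_\varepsilon)R(\alpha/\alpha').$$
By (2.3), $R\hat G_1\hat G_2=\hat G_2\hat G_1R$. For the second chirality the argument of $R$ is $\alpha'/\alpha$, and $R(1/z)$ is proportional to $R(z)^{-1}$. After transposition we get the same relation with the same $R$. Hence the traces (3.1) commute.

For $x>0$ the numbers $(q-q^{-1})\zeta$ and $(q-q^{-1})\bar\zeta$ are real. Then (2.1) gives $G_{ab}^*=q^{-e^2}G_{-a,-b}$ in both factors, where $e=(a-b)/2$. Moving $q^{2an}$ to the left produces $q^{2e^2}$. Thus ${\bf T}^*={\bf T}$. Q.E.D.

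### 3.3 Proof of $[{\bf T}(x),H]=[{\bf T}(x),P]=0$

We first derive an intertwining relation. Write $G_u=G_{[0,u]}$ and $G^u=G_{[u,2\pi]}$. By (2.2),
$$q^{\varepsilon\sigma}S_\varepsilon G=\int G^uq^{\varepsilon\sigma}V_\varepsilon(u)G_u\,du,\qquad GS_\varepsilon q^{-\varepsilon\sigma}=\int G^uq^{-\varepsilon\sigma}V_\varepsilon(u)G_u\,du.$$
The difference of the integrands is $-\alpha^{-1}\partial_u(G^u\sigma_{-\varepsilon}G_u)$. Therefore
$$\alpha\big(q^{\varepsilon a}S_\varepsilon G_{ab}-q^{-\varepsilon b}G_{ab}S_\varepsilon\big)=\delta_{b,\varepsilon}G_{a,-\varepsilon}-\delta_{a,-\varepsilon}G_{\varepsilon,b}.\tag{3.2}$$

Put $s_\varepsilon=\int_0^hV_\varepsilon$, $\bar G=G(-\bar\alpha)$ and ${\bf T}_h=e^{ihL_0}{\bf T}e^{-ihL_0}$. We compute modulo terms of norm $O(h^{2-2g})$. In ${\bf T}_h$ the interval $[0,2\pi]$ is replaced by $[h,2\pi+h]$. We factor out $G^h$, and use (2.2) and $s_\varepsilon G^h_{ab}=q^{-\varepsilon(a-b)}G^h_{ab}s_\varepsilon$. This gives
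$${\bf T}_h-{\bf T}\equiv\alpha(1-q^{-2})\sum_{\varepsilon,a,b}q^{-2an+\varepsilon b}\,G^h_{ab}s_\varepsilon\otimes\big(\delta_{a,-\varepsilon}\bar G_{\varepsilon,b}-\delta_{b,\varepsilon}\bar G_{a,-\varepsilon}\big),$$
$$\nu\sum_\varepsilon[s_\varepsilon\bar S_\varepsilon,{\bf T}]\equiv\nu\sum_{\varepsilon,a,b}q^{-2an}\,G^h_{ab}s_\varepsilon\otimes\big(q^{\varepsilon(a+b)}\bar S_\varepsilon\bar G_{ab}-\bar G_{ab}\bar S_\varepsilon\big).$$
The right sides agree, by (3.2) for $\bar G$ and the relation $\alpha\bar\alpha(1-q^{-2})=\nu$.

By (2.4) this means $\|[{\bf T},e^{-ihI}]\|=o(h)$. Since $\|[{\bf T},e^{-ihI}]\|\le k\|[{\bf T},e^{-ihI/k}]\|$ for every $k$, the commutator vanishes. The same argument applies to $\bar I$. Theorem 3.1 is proved. Q.E.D.

### 3.4 The Conformal Transfer Matrix

The operator ${\bf T}^c(x)=\sum_aq^{-2an}G_{aa}(\alpha)$ is the transfer matrix of [BLZ1], with $\lambda=\vartheta:=(q-q^{-1})\zeta$. It preserves $n$ and $N$. We write $p=gn$, and $T_p(x)$ for its eigenvalue on $|n\rangle$. From (3.2) we obtain
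$$\alpha[S_\varepsilon,{\bf T}^c]=-(q^{2\varepsilon n-1}-q^{1-2\varepsilon n})\,G_{\varepsilon,-\varepsilon}.\tag{3.3}$$

We use the known vacuum eigenvalue. For $p\ge0$, let $0<x_0(p)<x_1(p)<\cdots$ be the eigenvalues of
$$-\psi''+(e^y+p^2)\psi=\kappa^{-1}xe^{gy}\psi,$$
where $\psi\sim e^{py}$ at $-\infty$ and $\psi\to0$ at $+\infty$. Put $D_p(x)=\prod_j(1-x/x_j(p))$.

**Theorem 3.3** ([DT], [BLZ3]; for the WKB expansion see also [BLZ4]). *We have*
$$T_p(x)D_p(x)=e^{2\pi ip}D_p(q^2x)+e^{-2\pi ip}D_p(q^{-2}x).\tag{3.4}$$
*In closed sectors that avoid the positive axis,*
$$\log D_p(x)=c(-x)^\rho-\frac pg\log(-x)+{\rm const}+d\,(-x)^{-\rho}+o(|x|^{-\rho}),\tag{3.5}$$
*with $d=-2\pi(p^2/g-1/24)/\sin(\pi\xi/2)$.*

On the rays $\arg x=\pm\delta$, one term on the right of (3.4) dominates exponentially. Applying PL between these rays, we see that (3.4) and (3.5) imply, for any value of $d$,
$$\log T_p(x)=mx^\rho+2d\sin(\pi\xi/2)\,x^{-\rho}+o(x^{-\rho})\qquad(x\to+\infty).\tag{3.6}$$

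Define
$$F(X)=\frac1i\log\frac{1-q^{-2}X}{1-q^2X},\qquad F(0)=0.$$
On the positive axis $F$ increases to $2\pi(1-2g)$. For $x>0$ the right side of (3.4) equals $2|D_p(q^2x)|\cos(Z_p/2)$, where $Z_p(x)=\sum_jF(x/x_j(p))-4\pi p$. By (2.1), $T_0(x)>0$. Hence
$$Z_p(x_j(p))=(2j+1)\pi\tag{3.7}$$
holds for $p=0$, and by continuity for all $p\ge0$. It follows that $T_p(x)\ne0$ for $x\ge x_0(p)$. A test function centred at $y=2\log(1+p)$ gives $x_0(p)\le C(1+p)^{1/\rho}$. So there is $\delta>0$ such that, for large $x$,
$$T_p(x)\neq0\qquad(0\le p\le\delta x^\rho).\tag{3.8}$$

For alternating signs, the sums $\sum\varepsilon_je^{iku_j}$ are bounded for each $k$. So the matrix elements of $G_{aa}$ between finite vectors are $O(T_0(x))$. By (3.2) the other entries have the same exponential growth. Lemma 2.1 gives
$$\|G_{ab}(\alpha)\|\le\max(1,|e^{mx^\rho}|).\tag{3.9}$$

The next statement is the key estimate.

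**Proposition 3.4.** *Put $\mathcal J(x)=\dfrac{x^\rho}{4\pi}\Big(1-\dfrac{{\bf T}^c(x)}{T_0(x)}\Big)$. For large $x>0$ we have $|\mathcal J(x)|\le C(1+L_0)$, with $C$ independent of $x$ and $n$. On each level of each $F_n$, $\mathcal J(x)\to L_0$ as $x\to+\infty$.*

*Proof.* Consider spin configurations $\sigma(u)=\pm1$ on the circle, with jumps $2\varepsilon_j$ at the points $u_j$. Give a configuration with $k$ jumps the weight $\vartheta^k\Delta\,du/T_0(x)$. This is a rotation invariant probability measure. By (2.1),
$$\frac{{\bf T}^c(x)}{T_0(x)}=\mathbb E:\!\exp\Big(-i\int\sigma(u)j(u)\,du\Big)\!:,\qquad j=p+\tfrac12\varphi'.\tag{3.10}$$

By Lemma A.3 the measure is a limit of ferromagnetic Ising models with pair interactions in zero field. For such models, Shlosman's theorem [S] states that the joint cumulants $U_{2l}$ of $2l$ spins satisfy $(-1)^{l-1}U_{2l}\ge0$. The odd cumulants vanish. Put $\gamma_{2l}=\int|U_{2l}|\,du_1\cdots du_{2l}$. Then
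$$\log\frac{T_p}{T_0}=-\sum_{l\ge1}\frac{\gamma_{2l}}{(2l)!}p^{2l}.$$
By Pringsheim's theorem, the radius of convergence is a real zero of $T_p$. By (3.8) it is at least $\delta x^\rho$. Since $|T_p/T_0|\le e^{2\pi|p|}$, the Borel–Carathéodory inequality gives
$$\gamma_{2l}/(2l)!\le C^{l}x^{\rho(1-2l)}.\tag{3.11}$$

The right side of (3.10) is the normal ordered exponential of $\sum_l\frac{(-1)^l}{(2l)!}\int U_{2l}\,j(u_1)\cdots j(u_{2l})$. Write $j=p+j^++j^-$, where $j^+$ annihilates. On vectors $\psi$ of level at most $N$ we have
$$\|j^+(u)\psi\|\le N\|\psi\|,\qquad\int\|j^+(u)\psi\|^2du\le2N\|\psi\|^2 .$$

Expand the exponent. Terms that contain $j^+$ but no $j^-$, or conversely, vanish by rotation invariance. In each remaining nonscalar term select one $j^+$ and one $j^-$. In a normal ordered product of such terms, bound each unselected factor by $N+|p|$, and apply the Cauchy–Schwarz inequality to the selected ones. Every one-variable marginal of $|U_{2l}|$ equals $\gamma_{2l}/2\pi$. So each term contributes a factor at most $N(N+|p|)^{2l-2}\gamma_{2l}/(2l)!$. On level $N$ we obtain
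$$\Big\|\frac{{\bf T}^c}{T_0}-1\Big\|\le\exp\Big((N+p^2)\sum_{l\ge1}3^{2l}(N+|p|)^{2l-2}\frac{\gamma_{2l}}{(2l)!}\Big)-1.$$
By (3.11) this is at most $C(N+p^2)x^{-\rho}$ when $N+p^2\le\delta'x^\rho$, for a small $\delta'>0$. When $N+p^2>\delta' x^\rho$, the same bound follows from (3.9) and (3.6). This proves the first claim.

On a fixed level, the same expansion gives
$$\frac{{\bf T}^c}{T_0}=1-\frac12\Big(\chi_0p^2+g\sum_kk\chi_ka_k^*a_k\Big)+O(x^{-2\rho}),\qquad\chi_k=\mathbb E\Big|\int\sigma(u)e^{iku}du\Big|^2.\tag{3.12}$$
By (3.6), $x^\rho\chi_0\to8\pi/g$.

To find $\chi_k$, choose $p$ with $2p+g=-k$. By (3.3), $S_+$ then sends $|n\rangle$ to an eigenvector of ${\bf T}^c$ with the same eigenvalue. This vector has level $k$ and a nonzero component along $a_k^*|n+1\rangle$. Comparing that component in (3.12), we get
$$\chi_0p^2=\chi_0(p+g)^2+gk\chi_k+O(x^{-2\rho}).$$
Thus $\chi_k=\chi_0+O(x^{-2\rho})$, and the second claim follows. Q.E.D.

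### 3.5 Proof of the Asymptotic Formula

Let $v\in F_n$ be finite, and let $\psi$ lie in the domain of $L_0^{1/2}$. We claim that, as $x\to+\infty$,
$$\frac{x^\rho}{4\pi\alpha T_0(x)}\langle v,G_{\varepsilon,-\varepsilon}\psi\rangle\longrightarrow iq^{2\varepsilon n-1}\langle v,V_\varepsilon(0)\psi\rangle.\tag{3.13}$$

By (3.3), the left side times $q^{2\varepsilon n-1}-q^{1-2\varepsilon n}$ equals $\langle v,[S_\varepsilon,\mathcal J]\psi\rangle$. The vector $S_\varepsilon^*v$ lies in the domain of $L_0^{1/2}$, because
$$e^{ihL_0}S_\varepsilon e^{-ihL_0}-S_\varepsilon=(q^{4\varepsilon n-2}-1)\int_0^hV_\varepsilon\tag{3.14}$$
has norm $O(h^{1-g})$. By Proposition 3.4 and dominated convergence, the limit is
$$\langle v,[S_\varepsilon,L_0]\psi\rangle=i(q^{4\varepsilon n-2}-1)\langle v,V_\varepsilon(0)\psi\rangle.$$
This proves (3.13) when $q^{4\varepsilon n-2}\ne1$.

For the other values of $n$, identify all the Fock spaces, keep $v$ and $\psi$ fixed, and vary $n$. By (2.1) and (3.9), the left side of (3.13) is entire in $n$, of exponential type independent of $x$. Its product with $q^{2\varepsilon n-1}-q^{1-2\varepsilon n}$ is polynomially bounded on the real axis, uniformly in $x$. So these products form a normal family, and they converge locally uniformly in $\mathbb C$. The maximum principle extends (3.13) to all $n$.

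*Proof of Theorem 3.2.* Let $\Psi$ be the eigenvector. Choose a finite vector $v$ in one summand of $\mathcal H_{\theta,w}$ with $\langle v,\Psi\rangle\ne0$. We expand $G(-\bar\alpha)$ to first order. By (3.9) and $\bar\alpha^2=O(1/x)$,
$${\bf T}(x)={\bf T}^c(x)\otimes1-\bar\alpha(q-q^{-1})\sum_\varepsilon q^{-2\varepsilon n}G_{\varepsilon,-\varepsilon}(\alpha)\otimes\bar S_\varepsilon+O(T_0(x)/x)$$
in norm. Note that $1/x=o(x^{-\rho})$. Propositions 2.4 and 3.4 and formula (3.13) give
$$\frac{x^\rho}{4\pi}\Big(1-\frac{T(x)}{T_0(x)}\Big)\langle v,\Psi\rangle\longrightarrow\langle L_0v,\Psi\rangle+i\nu\sum_\varepsilon\langle v,V_\varepsilon(0)\bar S_\varepsilon\Psi\rangle=\big(I+\tfrac1{24}\big)\langle v,\Psi\rangle.$$
Together with (3.6) at $p=0$, this is the first formula. The second follows by exchanging the chiralities. Q.E.D.

## 4 The Baxter Operator ${\bf Q}(x)$

In this section $\mathcal H=\mathcal H_{0,0}$. The charge conjugation ${\sf C}=\eta\otimes\eta$ commutes with $H$, $P$ and ${\bf T}(x)$.

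### 4.1 Bethe Ansatz

**Definition 4.1.** Let $A(\alpha)=\Omega[\alpha,\alpha]$ be the ordered exponential of $\alpha\int(V_++V_-)$. Let $\Pi$ be the projection of $\bigoplus_{n,\bar n\in\mathbb Z}F_n\otimes F_{\bar n}$ onto $\mathcal H$. We set
$${\bf Q}(x)=\Pi\,q^{-2n^2}\big(A(\alpha)\otimes A(\bar\alpha)\eta\big)\,\Pi .$$

This operator is bounded and holomorphic in $x\in\mathbb C^\times$. Fix an orthonormal basis of $\mathcal H$ consisting of joint eigenvectors of $H,P,{\sf C},{\bf T}(x)$. For a basis vector $\Psi$ put $Q(x)=\langle\Psi,{\bf Q}(x)\Psi\rangle$. The following three theorems are the main results of the paper.

**Theorem 4.1.** *For every basis vector,*
$$T(x)Q(x)=Q(q^2x)+Q(q^{-2}x),\tag{4.1}$$
$$Q(x)=C_\Psi\prod_{j\ge0}\Big(1-\frac x{x_j}\Big)\Big(1-\frac{\bar x}{\bar x_j}\Big),\qquad C_\Psi\ne0.\tag{4.2}$$
*All but finitely many of the $x_j$ and $\bar x_j$ are positive, and*
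$$x_j^\rho=(2j+1)\pi-\frac{E+P}{mj}+o(j^{-1}),\qquad\bar x_j^\rho=(2j+1)\pi-\frac{E-P}{mj}+o(j^{-1}).\tag{4.3}$$

We extend $F$ to complex arguments. For $|X|<1$ we use its Taylor series, and for $|X|>1$ we use the relation
$$F(X)+F(1/X)=2\pi(1-2g).\tag{4.4}$$
On $|X|=1$ we use the inner boundary value, except that for $F(x_j/x_k)$ and $F(\bar x_j/\bar x_k)$ with $j>k$ we use the outer one.

**Theorem 4.2.** *Suppose that no two zeros of $Q$ have ratio $q^2$. This is automatic for irrational $g$. Then there are integers $l_j,\bar l_j$, almost all zero, such that*
$$\sum_kF\Big(\frac{x_j}{x_k}\Big)-\sum_kF\Big(\frac\Lambda{x_j\bar x_k}\Big)=2\pi\big(j+\tfrac12-l_j\big),\tag{4.5}$$
$$\sum_kF\Big(\frac{\bar x_j}{\bar x_k}\Big)-\sum_kF\Big(\frac\Lambda{\bar x_jx_k}\Big)=2\pi\big(j+\tfrac12-\bar l_j\big).$$
*The energy and the momentum are*
$$E=\sum_j(l_j+\bar l_j)-\frac1{12}-\frac1\pi\sum_{j,k}F\Big(\frac\Lambda{x_j\bar x_k}\Big),\qquad P=\sum_j(l_j-\bar l_j).\tag{4.6}$$

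**Theorem 4.3.** *Let $g$ lie outside a certain countable set. Then, for all but countably many $\mu$, the functions $Q$ of different basis vectors are not proportional.*

**Example.** As a check, put $l_j=\bar l_j=0$ and $x_j=\bar x_j=x_j(0)$ in (4.6). We have $\sum_j1/x_j(0)=\Gamma(g)^2\Gamma(1-2g)/(\kappa\Gamma(1-g)^2)$. To order $\mu^2$ we obtain
$$E=-\frac1{12}-2\pi^2\mu^2\,\frac{\Gamma(g)^2\,\Gamma(1-2g)}{\Gamma(1-g)^2\,\Gamma(2g)}.$$
This is the value given by second order perturbation theory for the ground state.

### 4.2 Proof of the Baxter Equation

We multiply (3.1) by ${\bf Q}$ and apply (2.3) in both factors. The resulting factor $q^{-(n+\bar n)\sigma}$ equals $1$ on $(1\otimes\eta)\mathcal H$. Hence
$${\bf T}(x){\bf Q}(x)=\Pi\,q^{-2n^2}\,{\rm tr}\big(\Omega[M]\otimes\Omega[\bar M]^t\big)(1\otimes\eta)\,\Pi,$$
$$M_\varepsilon=\alpha\big(q^{-\varepsilon\sigma}+(q-q^{-1})\sigma_\varepsilon\big),\qquad\bar M_\varepsilon=\bar\alpha\big(q^{-\varepsilon\sigma}-(q-q^{-1})\sigma_\varepsilon\big).$$
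The vector $(1,1)^t$ is an eigenvector of $M_\pm$ with eigenvalue $q\alpha$, and of $\bar M^t_\pm$ with eigenvalue $q^{-1}\bar\alpha$. On the quotient line the eigenvalues are $q^{-1}\alpha$ and $q\bar\alpha$. So the matrix under the trace is triangular, and
$${\bf T}(x){\bf Q}(x)={\bf Q}(q^2x)+{\bf Q}(q^{-2}x).$$
This proves (4.1). Q.E.D.

For $\bar\alpha=0$ the same computation shows that $\langle0|A(\alpha)|0\rangle$ solves (3.4) with $p=0$. For irrational $g$, a power series solution with constant term $1$ is unique. By continuity in $g$,
$$\langle0|A(\alpha)|0\rangle=D_0(x).\tag{4.7}$$
The left side is the Coulomb gas partition function studied in [FLS].

### 4.3 Asymptotics of ${\bf Q}(x)$

**Proposition 4.4.** *We have ${\bf Q}(x^*)={\bf Q}(x)^*$, and*
$$\|{\bf Q}(x)\|\le C\max\big(1,|e^{c(-x)^\rho}|\big)\qquad(|x|\ge1).\tag{4.8}$$
*The same bound holds with $\bar x$ in place of $x$. In the weak topology, ${\bf Q}(x)/D_0(x)\to{\sf C}$ as $x\to-\infty$, and ${\bf Q}(x)/D_0(\bar x)\to1$ as $\bar x\to-\infty$.*

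*Proof.* By (2.1), the block of $A$ from $F_n$ to $F_{n'}$ is $q^{(n'-n)^2/2}\mathcal A_{n'n}$, where $\mathcal A_{n'n}^*=\mathcal A_{nn'}$ for real $\zeta$. The corresponding block of ${\bf Q}$ has the total phase $q^{n^2-n'^2}$. This gives the first claim.

By (A.1) and (4.7), the matrix elements of $A$ between finite vectors are $O(e^{(c+\delta)|x|^\rho})$ for all $\delta>0$. On the ray $\arg(-x)=\pi(1-g)$, the operator $A(\alpha)$ is isometric and $A(\bar\alpha)$ is bounded for $|x|\ge1$. So ${\bf Q}$ is bounded on this ray, and by the first claim also on the conjugate ray. Now PL gives (4.8), as in Lemma 2.1.

As $x\to-\infty$, $A(\bar\alpha)\to1$ in norm. Because of $\Pi$, only the blocks of $A(\alpha)$ from $F_n$ to $F_{-n}$ survive. By Lemma 2.1, each block of $A/D_0$ is bounded. Take a blockwise weak limit point of $A/D_0$. Write its part that sends each $F_n$ to $F_{-n}$ as $q^{2n^2}Y\eta$, so that $Y$ preserves $n$. We show that $Y=1$.

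For $n'=-n$, the integrand of $A$ given by (2.1) is symmetric and periodic. So these blocks commute with $L_0$, and so does $Y$. By (4.7), $Y|0\rangle=|0\rangle$.

Next we integrate $\partial_u(A_{[u,2\pi]}q^{2\varepsilon n}A_{[0,u]})$ and use (2.2). This gives
$$q^{2\varepsilon n}A-Aq^{2\varepsilon n}=\alpha(1-q^{-2})\big(q^{2\varepsilon n}S_\varepsilon A-AS_{-\varepsilon}q^{2\varepsilon n}\big).$$
Dividing by $\alpha D_0$ and passing to the limit, we get $[Y,S_\varepsilon]=0$.

By (3.14), $Y$ then commutes with the currents $V_\pm(u)$ between $F_{n-1}$ and $F_n$, provided $q^{4n-2}\ne1$. On these two spaces it commutes with $:\!e^{i\varphi(u)-i\varphi(u')}\!:$, hence with the oscillators, and so it is scalar on each. Since $q^4\ne1$, every $F_n$ belongs to such a pair. Finally, $S_+$ is nonzero on every $F_n$, so all the scalars are equal. Thus $Y=1$, and ${\bf Q}/D_0\to\eta\otimes\eta$.

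For $\bar x\to-\infty$, the same result in the second factor gives the limit $1\otimes\eta^2=1$. Q.E.D.

### 4.4 Proof of the Product Formula

We now complete the proof of Theorem 4.1. We treat $x\to\infty$; the other end is identical.

*The large zeros.* The function $Q(x)e^{-c(-x)^\rho}$ is bounded for $|\arg(-x)|\le\pi(1-g)$, $|x|\ge1$. By Proposition 4.4 it has a nonzero limit on the negative axis. By Montel's theorem the limit is uniform in closed subsectors. In the same way, (3.9) and Theorem 3.2 give $T(x)e^{-mx^\rho}\to1$ in closed subsectors of $|\arg x|<\pi(1-g)$.

For $\pi g/2\le|\arg x|\le\pi g+\delta$, these facts and (4.8) show that one term on the right of (4.1) dominates the other. So $Q$ has no large zeros outside the sector $|\arg x|\le\pi g/2$. In that sector
$$T(x)Q(x)=Q(q^2x)(1+e^{iZ}),\qquad Z=\frac1i\log\frac{Q(q^{-2}x)}{Q(q^2x)}=x^\rho+o(1),$$
and $Z$ is real on the real axis. Hence the large zeros are simple and positive. They are the solutions $x_j$ $(j\ge j_0)$ of $Z=(2j+1)\pi$. The same holds for $D_0$, with the function $Z_0$ of (3.7). So
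$$u_j:=\log\big(x_j/x_j(0)\big)=o(1/j).$$
We define $\bar x_k$ $(k\ge k_0)$ in the same way.

*Counting the zeros.* The function $Q$ has order less than $1$ at both ends. Therefore
$$Q=x^l\,B_0(x)\prod_{j\ge j_0}(1-x/x_j)\prod_{k\ge k_0}(1-\bar x/\bar x_k),$$
where $l\in\mathbb Z$ and $B_0$ is a polynomial with $B_0(0)\ne0$. As $x\to-\infty$, the first product is $D_0(x)|x|^{-j_0+o(1)}$. The two nonzero limits in Proposition 4.4 give $l+\deg B_0=j_0$ and $-l=k_0$. So $B_0$ has exactly $j_0+k_0$ zeros. We name them $x_j$ $(j<j_0)$ and $\Lambda/\bar x_k$ $(k<k_0)$, in any order. This proves (4.2).

Comparison with $Z_0$ shows that, for large $x>0$, no multiple of $2\pi$ is missing from the formula
$$Z=\sum_kF(x/x_k)-\sum_kF(\bar x/\bar x_k).\tag{4.9}$$

*The next term of $Z$.* Put $s=\log x$ and
$$K(s)=\frac1{2\pi}\partial_sF(e^s)=\frac1{2\pi}\frac{\sin2\pi g}{\cosh s-\cos2\pi g},\qquad\tilde K(\omega)=\int e^{\omega s}K(s)\,ds=\frac{\sin\pi(1-2g)\omega}{\sin\pi\omega}.$$
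The only zeros of $1-\tilde K$ in $|{\rm Re}\,\omega|<1$ are the simple zeros $\pm\rho$.

Fix a large $s_0$ at which $Z\in2\pi\mathbb Z$. For $s>s_0$, the number of $x_j$ with $|x_j|<e^s$ is $(Z+B)/2\pi$, where $B(s)=-2\,{\rm Im}\log(1+e^{iZ(s+i0)})$. So (4.9) reads
$$Z=K*\big((Z+B)1_{s>s_0}\big)+O(e^{-s})\qquad(s\to+\infty).$$
In the term with $B$ we shift the contour slightly into the upper half-plane, where $e^{iZ}$ decays doubly exponentially. This term is therefore $O(e^{-s})$.

Since $\tilde K(\rho)=1$, the bounded function $z=(Z-e^{\rho s})1_{s>s_0}$ satisfies $z-K*z=O(e^{-|s|})$ on $\mathbb R$. We solve this equation by the Laplace transform in the strip $-\rho<{\rm Re}\,\omega<0$, and move the contour past $\omega=\rho$. This is allowed because $\tilde K/(1-\tilde K)$ decays exponentially in ${\rm Im}\,\omega$. We obtain a constant $b_\Psi$ such that
$$Z=x^\rho+b_\Psi x^{-\rho}+o(x^{-\rho}).\tag{4.10}$$

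It follows that $j^2u_j$ has a limit. Summing over the zeros in (4.2), we find that $\log Q$ has an expansion (3.5) with $p=0$ and some constant $d$. The definition of $Z$ gives $b_\Psi=-2d\cos(\pi\xi/2)$. The argument that led to (3.6) applies to (4.1), so Theorem 3.2 gives $2d\sin(\pi\xi/2)=-4\pi I$. Hence
$$b_\Psi=4\pi I/m=2\pi(E+P)/m.\tag{4.11}$$
Now (4.3) follows from (4.10). Q.E.D.

### 4.5 Proof of the Energy Formula

Suppose that $Q(x)=Q(q^2x)=0$. By (4.1), $Q$ then vanishes at all the points $q^{2k}x$. This is impossible for irrational $g$.

Under the hypothesis of Theorem 4.2, equation (4.1) gives $Q(q^{-2}x_j)/Q(q^2x_j)=-1$. This is (4.5) with some integers $l_j$. By (4.9), $l_j=0$ for large $j$. The equations for $\bar x_j$ are obtained in the same way.

The rest is a version of the sum rule of [DV]. Sum (4.5) over $j<L$, and subtract the sum of (3.7) with $p=0$. The pairs with $j,k<L$ cancel by (4.4). We get
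$$\sum_{j<L\le k}\Big[F\Big(\frac{x_j}{x_k}\Big)-F\Big(\frac{x_j(0)}{x_k(0)}\Big)\Big]=\sum_{j<L}\sum_kF\Big(\frac\Lambda{x_j\bar x_k}\Big)-2\pi\sum_{j<L}l_j.\tag{4.12}$$

Put $I'=I+1/24$. The function $Z_0$ satisfies (4.10) and (4.11) with $I=-1/24$. Therefore
$$u_j=-\frac{4\pi I'}{m\rho}\,x_j^{-2\rho}+o(j^{-2}).$$
The points $\log x_j$ have the asymptotic density $\rho e^{\rho s}/2\pi$. For large $j$, the summands on the left of (4.12) are $O((j/k)^{1/\rho}j^{-2})$, and $1/\rho>1$. So as $L\to\infty$ the left side converges, as a Riemann sum, to
$$-\frac{4\rho I'}m\int_0^\infty sK(s)\sinh\rho s\,ds=-\frac{2\rho I'}m\tilde K'(\rho)=-2\pi I'.$$
Here we used $\tilde K'(\rho)=\pi m/\rho$. Thus
$$I+\frac1{24}=\sum_jl_j-\frac1{2\pi}\sum_{j,k}F\Big(\frac\Lambda{x_j\bar x_k}\Big).$$
The same formula holds for $\bar I$, with $\bar l_j$ in place of $l_j$. The sum and the difference of the two formulas give (4.6). Q.E.D.

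### 4.6 Proof of the Simplicity of the Spectrum

The function $Q$, up to a factor, determines $T(x)$ by (4.1). It determines the eigenvalue of ${\sf C}$ by Proposition 4.4. So for Theorem 4.3 it suffices to show that the joint spectrum of ${\bf T}$ and ${\sf C}$ is simple.

We first treat ${\bf T}^c$. Fix a transcendental $\vartheta>0$. On a given level of $F_n$, the matrix (3.10) is analytic in $\sqrt g$ for $0\le g<1/2$. At $g=0$ the jumps of the spin do not interact, and $\chi_k=8\pi\vartheta\tanh(2\pi\vartheta)/(k^2+4\vartheta^2)$. Hence
$$\frac{{\bf T}^c}{T_0}=1-4\pi g\vartheta\tanh(2\pi\vartheta)\sum_k\frac{k\,a_k^*a_k}{k^2+4\vartheta^2}+o(g).$$
The sum has simple spectrum, because $\vartheta$ is transcendental. So the discriminant is not identically zero in $g$. We discard its zeros for all $n$ and all levels, and we also discard the rational $g$.

For the remaining $g$, an eigenvalue function of ${\bf T}^c$ determines $L_0=gn^2+N$, by Proposition 3.4. Hence it determines $|n|$ and $N$. So a joint eigenspace of ${\bf T}^c\otimes1$ and $1\otimes{\bf T}^c$ in $\mathcal H$ is either a line, or the sum of two lines with opposite values of $n$. In the second case ${\sf C}$ exchanges the two lines. Thus these operators together with ${\sf C}$ have simple joint spectrum.

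Now we vary $\mu$. The operators $e^{-ihI}$, $e^{-ih\bar I}$ and ${\bf T}$ (at fixed $\alpha$ or at fixed $\bar\alpha$) are entire in $\mu$ in norm, and $H$ has compact resolvent. By Rellich's theorem, the joint eigenspaces form real analytic families of constant dimension. The derivative of each $E$ is bounded by $\|\partial_\mu e^{-iH}\|$, so every family extends to $\mu=0$. There it lies in a joint eigenspace of ${\bf T}^c\otimes1$, $1\otimes{\bf T}^c$ and ${\sf C}$. Hence it has dimension one.

There are countably many families. Two of them have the same eigenvalues only on a discrete set of $\mu$. Q.E.D.

## A Coulomb Integrals

Between finite vectors, a product of $k$ currents is bounded by $\Delta$ times a polynomial in $k$. If $e=\sum\varepsilon_j\ne0$, we add $|e|$ opposite charges and average their positions over the circle. The added part of $\log\Delta$ has mean zero, so Jensen's inequality gives
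$$\Delta\le\text{the average of }\Delta_{\rm neutral}.\tag{A.1}$$

**Lemma A.1.** *The integral $\int_{J^k}\Delta\,du$ is finite. For fixed $e$ and $J$ and large $k$, it is at most $(C|J|^{1-g}k^g)^k$, where $C$ depends only on $g$.*

*Proof.* Neutralize by (A.1). Let $z_i$ and $z'_j$ $(1\le i,j\le l)$ be the positions of the two kinds of charges on the unit circle, with the added ones among the $z_j'$. Cauchy's determinant formula and Hadamard's inequality give
$$\Delta_{\rm neutral}=\Big|\det\frac1{z_i-z_j'}\Big|^{2g}\le\prod_i\Big(\sum_j|z_i-z'_j|^{-2}\Big)^g.$$
The set where $\sum_j|z-z'_j|^{-2}>\lambda^2$ has measure at most $Cl/\lambda$. To see this, remove arcs of length $1/\lambda$ around the $z_j'$ and apply Chebyshev's inequality. Since $2g<1$, the integral of each factor over $J$ is at most $C|J|^{1-2g}l^{2g}$. It remains to integrate over the $z'_j$. Q.E.D.

The proof also applies to points on nearby concentric circles, and with a slightly larger $g$. So the integrands remain uniformly integrable when $r^N$ is inserted between factors and $r\to1$. This justifies multiplication under the integral sign.

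Put $D(u)=\log|2\sin(u/2)|$.

**Lemma A.2.** *Let $D_r$ be continuous even functions of mean zero that tend pointwise to $D$. Suppose that $-D_r$ and $D_r-D$ have nonnegative Fourier coefficients. Let $\Delta_r$ be obtained from $\Delta$ by replacing $D$ with $D_r$. Then $\Delta_r\to\Delta$ in $L^1$. For neutral charges, $\int\Delta_r\le\int\Delta$ over the circle.*

*Proof.* For $k$ neutral charges, $\int\Delta=\mathbb E\,|\int:\!e^{i\chi}\!:du|^k$, where $\chi$ is a Gaussian field with covariance $-2gD$. Replacing $D$ by $D_r$ replaces $\int:\!e^{i\chi}\!:du$ by a conditional expectation. Jensen's inequality gives the bound, and Scheffé's lemma gives the convergence. The charged case follows from (A.1). Q.E.D.

The cutoff in Section 2.3 corresponds to $D_r=\log|1-r^2e^{iu}|$.

**Lemma A.3.** *The measure in (3.10) is a limit of finite Ising ferromagnets with pair interactions in zero field.*

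*Proof.* Replace $D$ on $[0,\delta]$ and on $[2\pi-\delta,2\pi]$ by its tangent lines at $\delta$ and $2\pi-\delta$, and subtract the mean. Call the result $D_\delta$. The functions $-D_\delta$ and $D_\delta-D$ are symmetric and convex on $(0,2\pi)$, so their Fourier coefficients are nonnegative. By Lemmas A.1 and A.2, the measures built from $D_\delta$ converge in total variation as $\delta\to0$.

For fixed $\delta$, restrict the jumps to a lattice of spacing $h$, with weight $\vartheta h$ for each jump. These Riemann sums converge as $h\to0$. With $\varepsilon_i=(\sigma_{i+1}-\sigma_i)/2$, the logarithm of the weight is
$$g\sum_{i,j}\varepsilon_i\varepsilon_jD_\delta((i-j)h)+\big(\log(\vartheta h)-gD_\delta(0)\big)\sum_i\varepsilon_i^2.$$
After summation by parts, the first sum is a ferromagnetic pair interaction, because $D_\delta$ is concave on $(0,2\pi)$. The second is ferromagnetic for small $h$. Q.E.D.
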